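# Singular weak solutions of the stationary Navier–Stokes equations in dimension eight and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $H^1$ weak solutions of the stationary Navier–Stokes equations need not be regular in the interior. In every dimension $n\ge8$ there is an explicit unbounded weak solution with zero force that satisfies the local energy equality. In all sufficiently high dimensions there are such solutions that are unbounded on every open set, so partial regularity fails too. Conversely, a weak solution in $L^q_{\rm loc}$ is smooth if $q\ge4$ and $q>(n-1)/2$. This threshold is sharp for $n\ge9$.

## 1. Introduction

On an open set $\Omega\subset\mathbb R^n$, with a smooth force $f$, consider
$$-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \operatorname{div}u=0. \tag{1}$$
A *weak solution* is a distributional solution with $u\in H^1_{\rm loc}$ and $p\in L^1_{\rm loc}$. Its head pressure is $H=\frac12|u|^2+p$. It is *suitable* if $u\in L^3_{\rm loc}$, $p\in L^{3/2}_{\rm loc}$ and
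$$\int|\nabla u|^2\varphi\le\int\Big(\tfrac12|u|^2\Delta\varphi+Hu\cdot\nabla\varphi+f\cdot u\,\varphi\Big)\qquad\text{for all }0\le\varphi\in C_c^\infty(\Omega). \tag{2}$$

### Previous results

**Is every weak solution smooth?** The answer is yes for $n\le4$ (Gerhardt [13], Giaquinta–Modica [14]). For $n\ge5$ the question is recorded as open by Li–Yang [17] and by Bang, Gui, Liu, Wang and Xie [2].

Frehse and Růžička [12] proved regularity for the Dirichlet problem if $u\in L^q$ with $q\ge4$ and $q>n/2$. Recent work removes point singularities under scale-invariant bounds for $n=5$ [5], and line singularities for $n\ge5$ when $|u|\le C/\operatorname{dist}(x,\text{line})$ [15]. Regular solutions *exist* on $\mathbb R^n$ and $\mathbb T^n$ in all dimensions (Wang–Yang [23], extending work of Frehse–Růžička, Struwe and Li–Yang). The irregular solutions constructed by Luo [18] and Cheskidov–Hou [6] lie in spaces well below $H^1$.

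**Are suitable weak solutions partially regular?** Struwe [20] proved this for $n=5$ and asked about higher dimensions. Dong and Strain [9] settled $n=6$. In both cases $x$ is a regular point if $\limsup_{r\to0}r^{4-n}\int_{B_r(x)}|\nabla u|^2$ is small. In general dimension, Tian and Xin [22] proved an a priori estimate for smooth solutions, assuming smallness at all centres and all small scales.

### New results

We answer the first question negatively for $n\ge8$, and the second negatively for all large $n$. Write $x=(z,y)\in\mathbb R^k\times\mathbb R^m$.

**Theorem 1.** *Let $k\ge1$, $m\ge7$, $n=k+m$ and $b=\frac{2k(m-4)}{m+2k-2}$. Then*
$$u=\frac b{|y|^2}\Big(-\frac{m-2}k\,z,\ y\Big),\qquad p=\frac{(m-2)b-b^2/2}{|y|^2}$$
*is a suitable weak solution on all of $\mathbb R^n$ with $f=0$, and equality holds in (2). It is unbounded near every point of $\{y=0\}$.*

For example, on $\mathbb R\times\mathbb R^7$,
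$$u=\frac{6}{7|y|^2}(-5z,\ y),\qquad p=\frac{192}{49|y|^2}.$$

**Theorem 2.** *There is $n_0$ with the following property. For every $n\ge n_0$ and $\varepsilon>0$ there is a suitable weak solution on $\mathbb R^n$, with $f=0$ and equality in (2), such that*
$$\|u\|_{H^1(B_1)}+\|u\|_{L^3(B_1)}+\|p\|_{L^3(B_1)}<\varepsilon$$
*and $u$ is essentially unbounded on every nonempty open set.*

This solution satisfies $r^{4-n}\int_{B_r(x)}|\nabla u|^2\to0$ at almost every $x$, yet it has no regular point.

**Theorem 3.** *Let $n\ge5$. If a weak solution of (1) has $u\in L^q_{\rm loc}(\Omega)$ with $q\ge4$ and $q>(n-1)/2$, then it is smooth in $\Omega$.*

For $k=1$, the solution in Theorem 1 belongs to $L^{(n-1)/2,\infty}_{\rm loc}$. So the threshold $(n-1)/2$ is optimal for $n\ge9$.

**What is not proved.** The first question remains open for $n=5,6,7$. We do not compute $n_0$ or decide the endpoint $q=(n-1)/2$. Our examples concern interior regularity and have only locally finite energy. They do not give a singular solution of the no-slip problem with smooth force.

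### Method

Our arguments are related to the two observations behind [2]. First, for $(-1)$-homogeneous solutions with $f=0$, the radial velocity and the head pressure are related by
$$(-\Delta+u\cdot\nabla)(x\cdot u)=2H. \tag{3}$$
Second, $H_+$ can be estimated by the Sobolev inequality on the sphere, which gains one dimension.

For $n\ge4$, such solutions vanish if they are smooth on the sphere [21]. We allow two poles. For $u=(-cz,by)/|y|^2$ with $z\in\mathbb R$, incompressibility gives $c=(m-2)b$. The $y$-equations give $H=c|y|^{-2}+\frac12c^2z^2|y|^{-4}$, and (3) reduces to $c+2b=2(m-4)$. This is the solution of Theorem 1 with $k=1$.

Theorem 2 follows by gluing singularities of this type. Theorem 3 uses analogues of both observations of [2] without assuming homogeneity.

Several ideas are borrowed. Velocities linear in some coordinates are classical in stagnation-point flow. Prescribing singular sets by gluing follows work on the Lane–Emden equation [4, 19]. Choosing cutoffs on good spheres is a known device [1, 3, 11]. Deducing regularity from a bound on $H_+$ is due to Frehse and Růžička [10]; see also [16, 17].

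## 2. A reduction, and the proof of Theorem 1

Consider the following system for a vector field $v$ and a function $g$ on $\mathbb R^m$:
$$\partial_iv_j=\partial_jv_i,\qquad\operatorname{div}v=g,\qquad-\Delta g+v\cdot\nabla g=\kappa g^2. \tag{4}$$
Let $\mathcal X$ be the Fréchet space of pairs $(v,g)$ with $v\in L^6_{\rm loc}$, $g\in L^3_{\rm loc}$ and $\nabla g\in L^2_{\rm loc}$. The distributional solutions of (4) form a closed subset of $\mathcal X$.

**Lemma 4.** *If $(v,g)\in\mathcal X$ solves (4) with $\kappa=1/k$, then*
$$u(z,y)=\big(-\kappa g(y)z,\ v(y)\big),\qquad p=g-\tfrac12|v|^2 \tag{5}$$
*is a suitable weak solution on $\mathbb R^{k+m}$ with $f=0$ and equality in (2). On solutions, the map (5) is continuous from $\mathcal X$ to $(H^1_{\rm loc}\cap L^3_{\rm loc})\times L^3_{\rm loc}$.*

*Proof.* The first two equations in (4) give $\Delta v=\nabla g$. Interior elliptic estimates therefore control $\nabla v$ in $L^3_{\rm loc}$ by $v$ and $g$ in $L^3_{\rm loc}$. So (5) is continuous on all pairs satisfying these two equations.

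For a smooth such pair, $\operatorname{div}u=-k\kappa g+g=0$ and $v\cdot\nabla v=\frac12\nabla|v|^2$. Hence
$$-\Delta u+u\cdot\nabla u+\nabla p=\big(\kappa z\,(\Delta g-v\cdot\nabla g+\kappa g^2),\ 0\big). \tag{6}$$
Apply this to mollifications $(v_\delta,g_\delta)$ of the given solution. By (4), $\Delta g\in L^{3/2}_{\rm loc}$. Thus the right side of (6) tends to zero in $L^{3/2}_{\rm loc}$. Also $u_\delta\to u$ in $H^1_{\rm loc}\cap L^3_{\rm loc}$ and $p_\delta\to p$ in $L^3_{\rm loc}$. We can therefore pass to the limit both in (6) and in its local energy equality. ∎

*Proof of Theorem 1.* Take $v=by/|y|^2$ and $g=(m-2)b/|y|^2$. This pair is in $\mathcal X$ because $m>6$. The derivatives in (4) are homogeneous of degree at least $-4>-m$, so they agree with the distributional derivatives. We have
$$-\Delta g=\frac{2(m-4)}{|y|^2}\,g,\qquad v\cdot\nabla g=-\frac{2b}{|y|^2}\,g.$$
Thus (4) reduces to $2(m-4)-2b=(m-2)b/k$, which is the definition of $b$. Apply Lemma 4. ∎

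## 3. The reduced system in a scale-invariant space

In Sections 3–5 we fix $m=7$ and treat $\kappa\in[0,1]$ as a parameter. We construct a singular solution with fast decay at $\kappa=0$, perturb it to small $\kappa$, and glue rescaled copies together.

For $1\le j\le4$, let $Y_j=L^{7/j,\infty}(\mathbb R^7)$, with the Banach norm
$$\|\phi\|_j=\sup_{0<|E|<\infty}|E|^{j/7-1}\int_E|\phi|.$$
This norm is invariant under translations and under $\phi\mapsto\varepsilon^{-j}\phi(\cdot/\varepsilon)$. Write $Y=Y_4$ and $\|\cdot\|=\|\cdot\|_4$.

Let $\Gamma=c|y|^{-5}$ be the fundamental solution of $-\Delta$. For $h\in Y$ put
$$T_1h=v_h=(\tfrac12y\Gamma)*h,\qquad T_2h=g_h=\Gamma*h,\qquad T_3h=\nabla g_h.$$
The kernel of $T_j$ is $O(|y|^{-3-j})$. By the Hardy–Littlewood–Sobolev inequality and interpolation, $T_j:Y\to Y_j$ is bounded. Hence $(v_h,g_h)\in\mathcal X$. This pair satisfies the first two equations of (4), and $-\Delta g_h=h$. It solves (4) exactly when
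$$\mathcal F_\kappa(h):=h+\mathcal B_\kappa(h,h)=0,\qquad \mathcal B_\kappa(h,\phi):=\tfrac12(v_h\cdot\nabla g_\phi+v_\phi\cdot\nabla g_h)-\kappa g_hg_\phi .$$
Set $[h]_E=\sum_{j=1}^3\|1_ET_jh\|_j$, so that $[h]_E\le C\|h\|$. Hölder's inequality gives
$$\|1_E\mathcal B_\kappa(h,\phi)\|\le C[h]_E[\phi]_E. \tag{7}$$
Write $A_h=2\mathcal B_\kappa(h,\cdot)$. A zero $h$ of $\mathcal F_\kappa$ is *nondegenerate* if $I+A_h$ maps $Y$ onto $Y$.

**Localization.** For concentric balls with $2r\le R$,
$$[1_{B_r}\phi]_{B_R^c}+[1_{B_R^c}\phi]_{B_r}\le C\frac rR\|\phi\|. \tag{8}$$
Indeed, $\int_{B_\rho}|\phi|\le C\rho^3\|\phi\|$. With the centre at $0$, this gives $|T_j(1_{B_r}\phi)|\le C(r/R)^3|y|^{-j}\|\phi\|$ outside $B_R$. Summing over dyadic shells, it also gives $|T_j(1_{B_R^c}\phi)|\le CR^{-j}\|\phi\|$ in $B_r$.

Define seminorms, all bounded by $\|\cdot\|$, by
$$\sigma_a(h)=\lim_{r\to0}\|1_{B_r(a)}h\|,\qquad\sigma_\infty(h)=\lim_{R\to\infty}\|1_{B_R^c}h\|.$$
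Let $S(h)=\{a\in\mathbb R^7\cup\{\infty\}:\sigma_a(h)>0\}$. By (8),
$$\lim_{r\to0}[h]_{B_r(a)}\le C\sigma_a(h),\qquad\lim_{R\to\infty}[h]_{B_R^c}\le C\sigma_\infty(h). \tag{9}$$

**Lemma 5.** *There is $\varepsilon_0>0$, independent of $\kappa$, such that $\sigma_a(h)\ge\varepsilon_0$ whenever $\mathcal F_\kappa(h)=0$ and $a\in S(h)$. If also $a\ne\infty$, then $g_h$ is essentially unbounded near $a$.*

*Proof.* By (7) and (9), $\sigma_a(h)\le C\sigma_a(h)^2$, which proves the first claim. If $g_h$ is bounded near $a$, then so is $v_h$, since $\Delta v_h=\nabla g_h$. Then $h=\kappa g_h^2-v_h\cdot\nabla g_h$ is in $L^2$ near $a$, and so $\sigma_a(h)=0$. ∎

We use the following form of Graves' theorem.

**Lemma 6.** *Let $L:Y\to Y$ be bounded and linear, and suppose every $\phi$ has a preimage of norm at most $C_0\|\phi\|$. Let $Q$ be $\frac1{2C_0}$-Lipschitz on the ball $\|\xi\|\le2C_0\|Q(0)\|$. Then $L\xi+Q(\xi)=0$ has a solution in this ball. In particular, every linear operator within distance $\frac1{2C_0}$ of $L$ is onto.*

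*Proof.* Put $\xi_0=0$ and $e_i=L\xi_i+Q(\xi_i)$. Choose $\xi_{i+1}$ with $L(\xi_{i+1}-\xi_i)=-e_i$ and $\|\xi_{i+1}-\xi_i\|\le C_0\|e_i\|$. Then $\|e_{i+1}\|\le\frac12\|e_i\|$, so $\xi_i$ converges to a solution. ∎

**Cylindrical coordinates.** Put $t=\log|y|$. Let $L^2_{\rm ul}$ consist of the functions on $\mathbb R\times S^6$ whose $L^2$ norms on $(t_0,t_0+1)\times S^6$ are bounded uniformly in $t_0$. Set $K_j=\{\phi:|y|^j\phi\in L^2_{\rm ul}\}$.

For $j\le3$ we have $Y_j\subset K_j$, because $7/j>2$. Also $K_4\subset Y$. Indeed, for $\phi\in K_4$ we have $|\{|\phi|>\lambda\}|\le CR^7+C\lambda^{-2}R^{-1}$ for all $R$, and we take $R=\lambda^{-1/4}$.

**Lemma 7.** *Suppose $v\in K_1$, $g\in K_2$ and $h\in K_4$ satisfy $\partial_iv_j=\partial_jv_i$, $\operatorname{div}v=g$ and $-\Delta g=h$ on $\mathbb R^7\setminus\{0\}$. Then $v=v_h$ and $g=g_h$.*

*Proof.* Cutting off a test function at radius $r$ produces errors $O(r^3)$, so the equations hold across $0$. Then $g-g_h\in K_2$ is harmonic, and it vanishes by the mean value property. The same argument now applies to $v-v_h\in K_1$. ∎

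## 4. A nondegenerate singular solution

In this section $\kappa=0$, except in Corollary 10. For
$$v=V(t)\,y/|y|^2,\qquad g=G(t)|y|^{-2},\qquad\partial_{|y|}g=-Z(t)|y|^{-3}, \tag{10}$$
system (4) becomes
$$V'=G-5V,\qquad G'=2G-Z,\qquad Z'=(V-3)Z. \tag{11}$$

**Lemma 8.** *System (11) has a positive solution on $\mathbb R$ that tends to $(3,15,30)$ at $-\infty$ and to $0$ at $+\infty$. It satisfies $V^2\le CZ$ and $M:=\sup Z<49$.*

*Proof. Existence.* Let $\mathcal C$ be the set of continuous $Z$ with $0\le Z\le\max(e^{-2t},e^{-3t})$, with the topology of locally uniform convergence. For $Z\in\mathcal C$ define
$$G(t)=\int_0^\infty e^{-2s}Z(t+s)\,ds,\qquad 7V(t)=G(t)+\int_0^\infty e^{-5s}Z(t-s)\,ds. \tag{12}$$
These functions satisfy the first two equations of (11), and $0\le V\le\frac1{12}e^{-2t}+\frac1{10}e^{-3t}$. In particular $V\le1$ for $t\ge0$. So the map $Z\mapsto\exp\int_0^t(V-3)$ sends $\mathcal C$ into itself. It is continuous by dominated convergence, and its image is precompact by Arzelà–Ascoli.

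The Schauder–Tychonoff theorem gives a fixed point, which is a positive solution of (11). For $t\ge0$ it satisfies $e^{-3t}\le Z\le e^{-2t}$ and $V,G\le e^{-2t}$.

*Boundedness.* Since $Z'\ge-3Z$, (12) gives $G\ge Z/5$ and $V\ge Z/35$. If $Z$ ever exceeded $105$, it would increase from then on, which is impossible. So $V,G,Z$ and all their derivatives are bounded.

*The limit at $-\infty$.* By (11), $V''+3V'-10V+Z=0$. Consequently
$$\frac d{dt}\Big[(V-3)V'+\tfrac32(V-3)^2+Z-30\log Z\Big]=V'^2+10(V-3)^2.$$
The bracket is bounded below, so $V-3\in L^2(-\infty,0)$. Since all derivatives are bounded, $V-3$, $V'$ and $V''$ tend to zero at $-\infty$. Hence $(V,G,Z)\to(3,15,30)$. Together with the bounds for $t\ge0$, this also gives $V^2\le CZ$.

*The bound on $M$.* Suppose $M\ge49$. Then $M$ is attained, and after a translation $Z(0)=M$ and $V(0)=3$.

For $s\ge0$ we have $V'+5V=G\ge\frac M5e^{-3s}\ge6e^{-3s}$. Thus $V(s)\ge3e^{-3s}$, and so $Z(s)\ge M\exp(-3s+1-e^{-3s})$. Jensen's inequality for the probability measure $5e^{-5s}ds$ gives
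$$G(0)\ge\tfrac M5e^{3/8}>14.$$
By (12), $V\le M/10$. Hence $Z(-s)\ge Me^{-(M/10-3)s}$, and
$$\int_0^\infty e^{-5s}Z(-s)\,ds\ge\frac M{2+M/10}>7.$$
Adding these bounds in (12) gives $7V(0)>21$, a contradiction. ∎

Fix this solution, define $v,g$ by (10), and put $\omega_0=|y|^{-4}VZ$. By Lemma 7, $(v,g)=(v_{\omega_0},g_{\omega_0})$. Thus $\mathcal F_0(\omega_0)=0$, and clearly $S(\omega_0)=\{0\}$.

**Proposition 9.** *The zero $\omega_0$ is nondegenerate.*

*Proof.* Let $\phi\in Y$ and $F=-|y|^4A_{\omega_0}\phi$. Then
$$|F|\le V|y|^3|\nabla g_\phi|+Z|y||v_\phi|,$$
so $Z^{-1/2}F\in L^2_{\rm ul}$ by Lemma 8. We will find a curl-free $\tilde v\in K_1$ and a function $\tilde g\in K_2$ with $\nabla\tilde g\in K_3$ such that, away from $0$,
$$\operatorname{div}\tilde v=\tilde g,\qquad-\Delta\tilde g+v\cdot\nabla\tilde g+\tilde v\cdot\nabla g=|y|^{-4}F. \tag{13}$$
This suffices. Indeed, $\xi=-\Delta\tilde g$ then lies in $K_4$, and Lemma 7 gives $(I+A_{\omega_0})(\phi+\xi)=\phi$.

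We treat the spherical mean of $F$ and the remainder separately.

*Step 1: $F=F(t)$.* Use the form (10) for $(\tilde v,\tilde g)$, with coefficients $(\alpha,\beta,\gamma)$. We need a bounded solution of
$$\alpha'=\beta-5\alpha,\qquad\beta'=2\beta-\gamma,\qquad\gamma'=(V-3)\gamma+Z\alpha+F.$$
The limiting matrix at $+\infty$ has eigenvalues $-5,2,-3$. At $-\infty$ the characteristic polynomial is $\lambda^3+3\lambda^2-10\lambda+30$. It has a root below $-5$. The other two roots have positive sum and positive product, hence positive real parts.

The system therefore has an exponential dichotomy on each half-line [7]. In particular, it has a bounded solution on each half-line. Let $E_\pm\subset\mathbb R^3$ be the spaces of values at $0$ of homogeneous solutions that are bounded at $\pm\infty$. Both have dimension two. If $E_+\ne E_-$, then $E_++E_-=\mathbb R^3$, and we can match the two half-line solutions at $0$.

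To see that $E_+\ne E_-$, observe that the homogeneous system preserves the cone $\{\alpha\le0,\ \beta\ge0,\ \gamma\ge0\}$ as $t$ decreases. Start in this cone at time $T$, normalize at time $0$, and let $T\to\infty$ along a subsequence. This gives a nonzero solution that lies in the cone for all $t$. It satisfies
$$(e^{5t}\alpha)'=e^{5t}\beta\ge0,\qquad\gamma'\le(V-3)\gamma.$$
Hence $\alpha,\beta,\gamma$ are integrable on $(0,\infty)$. So are their derivatives, and the solution is bounded there. Also $\alpha\not\equiv0$, since otherwise $\beta=\gamma=0$. By monotonicity, $\alpha\le-ce^{-5t}$ near $-\infty$ for some $c>0$. The value of this solution at $0$ thus lies in $E_+\setminus E_-$.

*Step 2: $F$ has zero spherical means.* Put $\tilde g=|y|^{-2}w$ and $\tilde v=-\nabla\eta$, where $w$ and $\eta$ have zero spherical means. Using $Z'/Z=V-3$, we rewrite (13) as
$$-(\eta''+5\eta'+\Delta_S\eta)=w,\qquad-Z\big(Z^{-1}(w'-2w)\big)'-\Delta_Sw+Z\eta'=F. \tag{14}$$

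On spherical harmonics of degree $\ell\ge1$, $-\Delta_S$ equals $\Lambda=\ell(\ell+5)\ge6$. We solve the first equation by convolution in $t$ with
$$k_\ell(t)=\frac{\min(e^{\ell t},e^{-(\ell+5)t})}{2\ell+5}.$$
Both $|k_\ell'|$ and $\sqrt\Lambda\,k_\ell$ are at most $e^{-|t|}$. So the maps $w\mapsto Jw:=\eta'$ and $w\mapsto\nabla_S\eta$ are bounded on $L^2$ and on $L^2_{\rm ul}$. The Fourier symbol of $J$ satisfies
$$\operatorname{Re}\frac{i\tau}{\tau^2+\Lambda-5i\tau}=-\frac{5\tau^2}{(\tau^2+\Lambda)^2+25\tau^2}\ge-\frac5{4\Lambda+25}\ge-\frac5{49}.$$

Let $\mathcal W$ be the Hilbert space of functions with zero spherical means and finite norm
$$\|w\|_{\mathcal W}^2=\iint Z^{-1}(w'^2+|\nabla_Sw|^2).$$
The second equation in (14) has the weak form $\mathfrak a(w,\psi)=\iint Z^{-1}F\psi$, where
$$\mathfrak a(w,\psi)=\iint Z^{-1}\big((w'-2w)\psi'+\nabla_Sw\cdot\nabla_S\psi\big)+\iint(Jw)\psi.$$
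This form is bounded on $\mathcal W$. Since $1+5M/49<6$, Poincaré's inequality on $S^6$ gives coercivity:
$$\mathfrak a(w,w)\ge\iint Z^{-1}\Big[(w'-w)^2+|\nabla_Sw|^2-\Big(1+\frac{5M}{49}\Big)w^2\Big]\ge c\|w\|_{\mathcal W}^2.$$
By Lax–Milgram there is a solution $w_i\in\mathcal W$ with right side $F1_{|t|<i}$.

To bound $w_i$ uniformly, let $\chi=e^{-\delta|t-t_0|}$ with $0<\delta\le\frac12$. Then
$$\mathfrak a(\chi w,\chi w)-\mathfrak a(w,\chi^2w)=\iint Z^{-1}(\chi'^2+2\chi\chi')w^2+\iint\big(J(\chi w)-\chi Jw\big)\chi w.$$
The kernel of $J-\chi J\chi^{-1}$ has norm at most $e^{-|t-s|}(e^{\delta|t-s|}-1)$. Hence the right side is at most $C\delta\|\chi w\|_{\mathcal W}^2$. For a fixed small $\delta$, testing with $\chi^2w_i$ gives
$$\|\chi w_i\|_{\mathcal W}^2\le C\iint\chi^2Z^{-1}F^2\le C,$$
uniformly in $i$ and $t_0$.

A subsequence converges weakly in $H^1_{\rm loc}$ to some $w$ with $w,w',\nabla_Sw\in L^2_{\rm ul}$. The exponential decay of the kernel lets us pass to the limit in $Jw_i$. So $w$ solves (14), and $\tilde v,\tilde g$ lie in the required spaces. ∎

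**Corollary 10.** *There is $\kappa_0>0$ such that, for $0\le\kappa\le\kappa_0$, the map $\mathcal F_\kappa$ has a nondegenerate zero $\omega$ with $S(\omega)=\{0\}$.*

*Proof.* Apply Lemma 6 with $L=I+2\mathcal B_0(\omega_0,\cdot)$ and $Q(\xi)=\mathcal B_0(\xi,\xi)-\kappa g_{\omega_0+\xi}^2$. The constant $C_0$ exists by Proposition 9 and the open mapping theorem. We obtain a zero $\omega$ with $\|\omega-\omega_0\|=O(\kappa)$. Its linearization is $L+O(\kappa)$, which is onto for small $\kappa$. Once $\|\omega-\omega_0\|<\varepsilon_0$, Lemma 5 gives $S(\omega)=S(\omega_0)$. ∎

## 5. Gluing, and the proof of Theorem 2

Fix $\kappa\le\kappa_0$ and $\omega$ as in Corollary 10.

**Lemma 11.** *Let $h$ be a nondegenerate zero of $\mathcal F_\kappa$ and let $a\in\mathbb R^7\setminus S(h)$. For small $\varepsilon>0$ there are nondegenerate zeros $h_\varepsilon$ with $S(h_\varepsilon)=S(h)\cup\{a\}$, such that $(v_{h_\varepsilon},g_{h_\varepsilon})\to(v_h,g_h)$ in $\mathcal X$ as $\varepsilon\to0$.*

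*Proof.* Translate so that $a=0$. Put $\omega^\varepsilon=\varepsilon^{-4}\omega(\cdot/\varepsilon)$, which is again a zero of $\mathcal F_\kappa$. Let $r=\varepsilon^{1/2}$ and $R=\varepsilon^{1/4}$. By (9) and scaling,
$$\delta_\varepsilon:=[h]_{B_R}+[\omega^\varepsilon]_{B_r^c}+r/R\to0.$$
Applying (7) on $B_r$ and on its complement gives $\|\mathcal B_\kappa(h,\omega^\varepsilon)\|\le C\delta_\varepsilon$. Next write
$$A_hA_{\omega^\varepsilon}=A_h(1_{B_r^c}A_{\omega^\varepsilon})+(1_{B_R}A_h)1_{B_r}A_{\omega^\varepsilon}+(1_{B_R^c}A_h1_{B_r})A_{\omega^\varepsilon}.$$
By (7) and (8), each operator in parentheses has norm at most $C\delta_\varepsilon$. So $\|A_hA_{\omega^\varepsilon}\|\le C\delta_\varepsilon$.

Let $L_\varepsilon=(I+A_h)(I+A_{\omega^\varepsilon})$. By scale invariance, $L_\varepsilon$ satisfies the hypothesis of Lemma 6 with $C_0$ independent of $\varepsilon$. Moreover,
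$$\mathcal F_\kappa(h+\omega^\varepsilon+\xi)=L_\varepsilon\xi+2\mathcal B_\kappa(h,\omega^\varepsilon)-A_hA_{\omega^\varepsilon}\xi+\mathcal B_\kappa(\xi,\xi).$$
Lemma 6 gives a zero $h_\varepsilon=h+\omega^\varepsilon+\xi_\varepsilon$ with $\|\xi_\varepsilon\|\le C\delta_\varepsilon$. Its linearization is $L_\varepsilon+O(\delta_\varepsilon)$, which is onto. Once $\|\xi_\varepsilon\|<\varepsilon_0$, Lemma 5 gives $S(h_\varepsilon)=S(h)\cup\{0\}$.

Finally, $\|\psi\|_{L^{6/j}(E)}\le C|E|^{j/42}\|\psi\|_j$. Using this inside and outside $B_r$, we see that $T_j\omega^\varepsilon\to0$ in $L^{6/j}_{\rm loc}$ for $j=1,2,3$. The same holds for $T_j\xi_\varepsilon$. This is convergence in $\mathcal X$. ∎

*Proof of Theorem 2.* Let $n_0=7+\lceil1/\kappa_0\rceil$. For $n\ge n_0$ take $k=n-7$ and $\kappa=1/k$. Let $\mathcal S$ be the closure in $\mathcal X$ of
$$\{(v_h,g_h):\ h\text{ is a nondegenerate zero of }\mathcal F_\kappa\text{ and }S(h)\text{ is finite}\}.$$
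Then $\mathcal S$ is a complete metric space of solutions of (4), and it contains $(0,0)$.

For a ball $D\subset\mathbb R^7$ and an integer $N$, consider the subset of $\mathcal S$ on which $\|g\|_{L^\infty(D)}>N$. It is open, and it is dense by Lemmas 11 and 5. Intersect these subsets over all $N$ and all balls with rational centre and radius. By Baire's theorem, the pairs for which $g$ is essentially unbounded on every ball are dense in $\mathcal S$.

Choose such a pair sufficiently close to $(0,0)$ and apply Lemma 4. The norms in Theorem 2 are then less than $\varepsilon$. Since $|u(z,y)|\ge\kappa|z||g(y)|$, the velocity is essentially unbounded on every nonempty open subset of $\mathbb R^n$. ∎

## 6. Proof of Theorem 3

After translating and rescaling, assume $\overline{B_1}\subset\Omega$. We prove smoothness near $0$. The letter $\mu$ denotes positive exponents that may change from line to line.

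We use the standard iteration lemma [8]. If $I\ge0$ is bounded on $[R,2R]$ and $I(r_1)\le\frac12I(r_2)+C(r_2-r_1)^{-\mu}$ for all $r_1<r_2$ in that interval, then $I(R)$ is bounded in terms of $C,\mu,R$.

The pressure satisfies
$$-\Delta p=\partial_i\partial_j(u_iu_j)-\operatorname{div}f=\partial_iu_j\,\partial_ju_i-\operatorname{div}f.$$
Since $u\in H^1_{\rm loc}\cap L^4_{\rm loc}$, it follows that $p,H\in L^2_{\rm loc}\cap W^{1,4/3}_{\rm loc}$. We may test (1) with $\varphi u$, so equality holds in (2). Adding the pressure equation gives
$$-\Delta H+u\cdot\nabla H=-|du|^2+F, \tag{15}$$
where $|du|^2=\frac12\sum_{i,j}(\partial_iu_j-\partial_ju_i)^2$ and $F=f\cdot u-\operatorname{div}f\in L^q_{\rm loc}$. Note that $u\cdot\nabla H\in L^1_{\rm loc}$.

**Step 1: estimating $H_+$ on spheres.** Let $\beta\in C^2$ be convex and nondecreasing, with $\beta'$ bounded. Let $\varphi\ge0$ be Lipschitz with compact support. Mollify (15), test with $\beta'(H_\delta)\varphi$, and use Fatou's lemma. This gives
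$$\int\beta''(H)|\nabla H|^2\varphi\le\int\big(\beta(H)u-\beta'(H)\nabla H\big)\cdot\nabla\varphi+\int\beta'(H)F\varphi.$$
The functions $|H|^{3/2}|u|$, $|H|^{1/2}|\nabla H|$ and $|H|^{1/2}|F|$ are locally integrable. By truncating $\beta''$, the inequality therefore extends to the function with $\beta=0$ on $(-\infty,0]$ and
$$\beta''(s)=s^{-1/2}\min(s,N)^{q-3/2}\qquad(s>0).$$

Put $w=H_+^{3/4}\min(H_+,N)^{q/2-3/4}$. With constants independent of $N$, we have
$$|\nabla w|^2\le C\beta''(H)|\nabla H|^2,\qquad \beta(H)\le Cw^2,\qquad w^{2/q}\le H_+,$$
$$\beta'(H)|\nabla H|\le Cw|\nabla w|,\qquad\beta'(H)\le Cw^{2-2/q}.$$
Hence $w\in H^1_{\rm loc}$ and
$$\int|\nabla w|^2\varphi\le C\int(w|\nabla w|+|u|w^2)|\nabla\varphi|+C\int(|F|^q+w^2)\varphi. \tag{16}$$

Let $\frac12\le r_1<r_2\le1$ and $d=r_2-r_1$. By Chebyshev's inequality there is a set $E\subset(r_1,r_2)$ with $|E|\ge d/2$ such that $\int_{\partial B_r}|u|^q\le C/d$ for $r\in E$. Take
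$$\varphi(x)=|E\cap(|x|,\infty)|/|E|.$$
The condition $q>(n-1)/2$ says exactly that $2q/(q-1)$ is below the Sobolev exponent $2(n-1)/(n-3)$ of the sphere. So, for almost every $r\in E$ and all $0<\delta<1$, Hölder's inequality and interpolation give
$$\int_{\partial B_r}|u|w^2\le Cd^{-1/q}\Big(\delta\int_{\partial B_r}|\nabla w|^2+\delta^{-\mu}\int_{\partial B_r}w^2\Big).$$
Taking $\delta$ to be a small multiple of $d^{1+1/q}$, we obtain from (16)
$$\int_{B_{r_1}}|\nabla w|^2\le\frac14\int_{B_{r_2}}|\nabla w|^2+Cd^{-\mu}\int_{B_{r_2}}w^2+C.$$

Since $\int_{B_1}w^{2/q}\le C$, interpolation also gives $\int_{B_{r_2}}w^2\le\delta\int_{B_{r_2}}|\nabla w|^2+C\delta^{-\mu}$ for all $0<\delta<1$. The iteration lemma now bounds $w$ in $H^1(B_{1/2})$ independently of $N$. Letting $N\to\infty$ yields
$$H_+\in L^\gamma(B_{1/2}),\qquad\gamma=\frac{qn}{n-2}>\frac n2.$$

**Step 2: radial velocity and head pressure.** Let $a\in B_{1/4}$ and $0<r\le\frac14$. Write $u_{\rm rad}=u\cdot(x-a)/|x-a|$. Test (1) with fields $\chi(|x-a|)(x-a)$. These are gradients, so the viscous term vanishes. For almost every $r$ we obtain
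$$\int_{B_r(a)}\big(|u|^2+np+f\cdot(x-a)\big)=r\int_{\partial B_r(a)}(u_{\rm rad}^2+p).$$
Define
$$\Theta_a(r)=-r^{2-n}\int_{B_r(a)}(|u|^2+np)=r^{2-n}\int_{B_r(a)}\Big(\frac{n-2}2|u|^2-nH\Big).$$
Differentiating gives
$$\Theta_a'(r)=r^{2-n}\int_{\partial B_r(a)}\big((n-2)u_{\rm rad}^2-2H\big)+O(r^2).$$
This is the form that the spherical mean of (3) takes without homogeneity.

By Step 1, $\int_{B_r(a)}H_+|x-a|^{2-n}\le Cr^\nu$, where $\nu=2-n/\gamma>0$. Hence, for $0<\rho<r$,
$$\rho^{2-n}\int_{B_\rho(a)}|u|^2+\int_{B_r(a)\setminus B_\rho(a)}\frac{|H|}{|x-a|^{n-2}}\le\Theta_a(r)+Cr^\nu. \tag{17}$$
Taking $r=\frac14$, we obtain
$$\int_{B_\rho(a)}(|u|^2+|p|)\le C\rho^{n-2},\qquad |H||x|^{2-n}\in L^1(B_{1/4}). \tag{18}$$

**Step 3: smallness.** For $\psi\in H^1(\mathbb R^n)$ put $\langle\psi\rangle=\sup_{x,\rho}\rho^{1-n}\int_{B_\rho(x)}|\psi|$. Then $|\psi|\le C\rho\,\mathcal M|\nabla\psi|+C\langle\psi\rangle/\rho$ almost everywhere, for every $\rho>0$, where $\mathcal M$ is the maximal operator. Optimizing in $\rho$ (Hedberg's argument) gives
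$$\|\psi\|_{L^4}^2\le C\langle\psi\rangle\|\nabla\psi\|_{L^2}. \tag{19}$$

Let $u^\lambda=\lambda u(\lambda\,\cdot)$ and $H^\lambda=\lambda^2H(\lambda\,\cdot)$. The first bound in (18) is invariant under this scaling. The second gives $H^\lambda\to0$ in $L^1_{\rm loc}(\mathbb R^n)$ as $\lambda\to0$.

Fix $R\ge1$, and let $R\le r_1<r_2\le2R$ and $d=r_2-r_1$. Apply (19) to a cutoff of $u^\lambda$, and then use the interior estimate for the pressure equation. For small $\lambda$ this gives
$$\|u^\lambda\|_{L^4(B_{r_1+d/2})}^2+\|H^\lambda\|_{L^2(B_{r_1+d/2})}\le C_Rd^{-\mu}\big(1+\|\nabla u^\lambda\|_{L^2(B_{r_2})}\big).$$
Since $u^\lambda$ is bounded in $L^2(B_{2R})$, (2) bounds $\int_{B_{r_1}}|\nabla u^\lambda|^2$ by an expression of the same form. By Young's inequality and the iteration lemma, $u^\lambda$ is bounded in $H^1_{\rm loc}\cap L^4_{\rm loc}$ and $H^\lambda$ is bounded in $L^2_{\rm loc}$.

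Along a sequence $\lambda_i\to0$ we therefore have $u^{\lambda_i}\to U$ in $L^3_{\rm loc}$ and $H^{\lambda_i}\to0$ in $L^{3/2}_{\rm loc}$. Equation (15), with $u\cdot\nabla H=\operatorname{div}(uH)$, shows that $du^{\lambda_i}\to0$ in $L^2_{\rm loc}$. So $U$ is curl-free and divergence-free, hence harmonic. Since $\int_{B_R}|U|^2\le CR^{n-2}$ for all $R$, we have $U=0$. Thus $\Theta_0(\lambda_i)\to0$.

For fixed $r$, $\Theta_a(r)$ is continuous in $a$. By (17), for every $\varepsilon>0$ there is therefore a neighbourhood of $0$ in which all balls satisfy
$$\rho^{2-n}\int_{B_\rho(a)}|u|^2\le\varepsilon^2.$$

**Step 4: regularity.** For small balls near $0$, put $D(\rho)=\int_{B_\rho(a)}|\nabla u|^2$, and let $\bar u$ be the mean of $u$ on $B_{2\rho}(a)$. Then $|\bar u|\le C\varepsilon/\rho$. Apply (19) to a cutoff of $u-\bar u$ and use Poincaré's inequality. This gives
$$\int_{B_\rho(a)}|u|^2|u-\bar u|^2\le C_n\varepsilon^2D(2\rho).$$
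We have $u\cdot\nabla u=\partial_j\big(u_j(u-\bar u)\big)$. Compare $u$ with the solution of the homogeneous Stokes system in $B_\rho(a)$ that has the same boundary values. The energy estimate and the interior Stokes estimate yield
$$D(\theta\rho)\le C_n(\theta^n+\varepsilon^2)D(2\rho)+C\rho^{n+2}\qquad(0<\theta<1).$$
Choose first $\theta$ and then $\varepsilon$ small, and iterate. We obtain $D(\rho)\le C\rho^{n-1}$, uniformly for $a$ near $0$. By Morrey's lemma, $u$ is Hölder continuous near $0$. Linear Stokes regularity then gives smoothness. ∎
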